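\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\AC}{\mathsf{AC}_0}
\newcommand{\ZO}{\{0,1\}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{An unconditional natural-proofs barrier\\ at the constant-depth frontier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lower-bound proof is \emph{$\AC$-natural} if it yields an $\AC$ circuit that reads a truth table and tells easy functions from random ones. Proofs by the Switching Lemma are of this kind, and give size $2^{\Omega(n^{1/(d-1)})}$ against depth $d$. Loff, Sherif, Talebanfard and Ugazio showed unconditionally that no $\AC$-natural proof gets beyond $2^{n^{7/(d-5)}}$, and asked whether the barrier can be brought down to the known lower bounds.

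We bring it down to $2^{O((n\log n)^{1/(d-1)})}$ for every $d\ge3$. That is, we construct a distribution on depth-$d$ circuits of this size whose truth tables fool all constant-depth circuits of size $2^{O(n)}$. The constant in the exponent does not depend on the distinguisher. The power $1/(d-1)$ is optimal, and the bound coincides, up to that constant, with the strongest lower bound now known for an explicit function, due to Li and Zhong. In particular, no $\AC$-natural proof shows a depth-three lower bound of $2^{\omega(\sqrt{n\log n})}$.

The generator is an OR of independent sparse random sets, each cut out of a coset of a low-density parity-check code by random clauses. The analysis rests on a list-size bound for such codes, and on a lemma saying that a distribution which fools $\AC$ after slight noise is added already fools $\AC$ without the noise.
\end{abstract}

\tableofcontents

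\section{Introduction}

\paragraph{The frontier for constant-depth lower bounds.}
H{\aa}stad \cite{Has86} proved that Parity needs depth-$d$ circuits of size $2^{\Omega(n^{1/(d-1)})}$. For forty years no explicit function was known to be harder. This changed in the autumn of 2026. OpenAI \cite{OAI26} obtained $2^{\omega(\sqrt n)}$ at depth three. Chukhin \cite{Chu26} obtained $2^{\Omega((n\log n/\log\log n)^{1/(d-1)})}$ for every $d\ge 3$, and Li and Zhong \cite{LZ26} improved this to
\begin{equation}\label{eq:frontier}
2^{\Omega((n\log n)^{1/(d-1)})}.
\end{equation}
Much more would be needed for Valiant's approach to logarithmic-depth circuits \cite{Val77}, which asks for $2^{\omega(n/\log\log n)}$ at depth three.

\paragraph{$\AC$-natural proofs.}
Following Razborov and Rudich \cite{RR97}, a \emph{natural property} is an efficient test on truth tables that rejects every easy function and accepts a noticeable fraction of all functions. It is \emph{$\AC$-natural} if the test is a constant-depth circuit of size polynomial in the length $2^n$ of the table. Loff, Sherif, Talebanfard and Ugazio \cite{LSTU26} showed that most of the classical techniques against constant depth give such properties.

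A distribution on easy functions whose truth tables fool $\AC$, called a \emph{pseudorandom function generator} (PRF), rules out all $\AC$-natural properties. By adapting the generator of Trevisan and Xue \cite{TX13}, the authors of \cite{LSTU26} built one of depth $d$ and size about $2^{n^{7/(d-5)}}$. This is nontrivial for $d\ge13$. They asked for a PRF at the frontier as it stood then.

\begin{question}[\cite{LSTU26}]\label{qu:prf}
Given $d\ge 3$, can polynomial-size $\AC$ tests on truth tables be fooled by a PRF of depth $d$ and size $2^{O(n^{1/(d-1)})}$?
\end{question}

They also proposed a candidate of size $2^{\tilde O(n^{1/(d-1)})}$ and conjectured that it is secure.

\paragraph{Main result.}
We give a PRF whose size is that of the present frontier \eqref{eq:frontier}.

\begin{theorem}[Natural-Proofs Barrier (informal, see Theorem~\ref{thm:prf} and Corollary~\ref{cor:barrier})]\label{thm:intro}
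For every $d\ge3$ there is a constant $C$ and a distribution on depth-$d$ circuits of size $2^{C(n\log n)^{1/(d-1)}}$ whose truth tables fool every constant-depth circuit of size $2^{O(n)}$. Hence no $\AC$-natural proof shows a lower bound of $2^{\omega((n\log n)^{1/(d-1)})}$ against depth $d$.
\end{theorem}

The formal version allows distinguishers of quasipolynomial size $2^{n^{O(1)}}$ and depth $n^{1/(3d-3)}$, and properties that hold for only a $2^{-O(n)}$ fraction of all functions. At depth $20$ the barrier moves from $2^{n^{7/15}}$ to $2^{O((n\log n)^{1/19})}$. At depth three it is $2^{O(\sqrt{n\log n})}$, which excludes an $\AC$-natural proof of $2^{n^{1/2+\varepsilon}}$, and with it the bound that Valiant's approach needs.

Since the Switching Lemma is $\AC$-natural, the best lower bound that such proofs can give is now known to be $2^{n^{1/(d-1)+o(1)}}$. Theorem~\ref{thm:intro} also establishes, with a different generator, the barrier that \cite{LSTU26} derived from their conjecture.

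\paragraph{What remains open.}
We answer Question~\ref{qu:prf} up to a factor $(\log n)^{1/(d-1)}$ in the exponent, and do not settle it as stated. If the proof of \eqref{eq:frontier} can be made $\AC$-natural, then this factor is necessary and Theorem~\ref{thm:intro} is tight. We do not know whether it can: that proof uses exponentially small correlations, which $\AC$ cannot test directly. Also, at its larger circuit size, the theorem of \cite{LSTU26} has smaller error than ours and covers a wider range of super-constant distinguisher depths.

\paragraph{Overview of the proof.}
Let $m\approx(n\log n)^{1/(d-1)}$, and identify a function with the set of points it accepts. Our PRF is a union $f=\bigcup_j F_j$ of $2^{O(m)}$ independent random sets. Each has density $2^{-\Theta(m)}$ and is computed in depth $d-1$ with an AND on top. There are three steps.

\begin{enumerate}
\item \emph{Noise can be removed} (Section~\ref{sec:noise}). Let $\xi$ be a truly random set of very small density. If $f\cup\xi$ fools $\AC$, then so does $f$. The reason is that $\AC$ can detect when one of the distinguisher's gates is sensitive to noise. If no gate is, then the majority values of the gates under noise form a consistent computation, which must be the noiseless one.

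\item \emph{Sparse sets suffice} (Section~\ref{sec:framework}). In the presence of $\xi$, we replace the $F_j$ by truly random sets one at a time. By the Switching Lemma each replacement matters only to second order. So besides the correct density, we need only upper bounds on $\Pr[A\subseteq F_j]$ for sets $A$ of size $n^{O(1)}$. This avoids the bounded independence and the finite-field arithmetic used in \cite{LSTU26}.

\item \emph{Constructing the sets} (Section~\ref{sec:sets}). A random CNF fails these upper bounds, because nearby points look alike to most clauses. We therefore work inside a coset of a sparse linear code with $m$ checks. We prove that the points of any small subset of a coset show many different patterns to a random clause. The checks have weight about $n\log n/m$, and computing them in depth $d-1$ is what determines $m$.
\end{enumerate}

\paragraph{Related work.}
Building a generator from a sequence of pseudorandom restrictions goes back to Ajtai and Wigderson \cite{AW85}. Matching first-order terms and bounding the remainder is in the spirit of polarizing random walks \cite{CHHL19}. Noise as an aid to fooling was studied by Haramaty, Lee and Viola \cite{HLV18}. Our way of removing it resembles the self-correction of low-sensitivity functions by Gopalan, Nisan, Servedio, Talwar and Wigderson \cite{GNSTW16}. The version of the Switching Lemma that we use is, for unbiased values, due to Kelley \cite{Kel21} and Lyu \cite{Lyu22}. We include the proof for biased values.

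Our codes are random low-density codes in the sense of Gallager \cite{Gal62}. Bounding list size through a union bound over tuples of codewords goes back to Zyablov and Pinsker \cite{ZP81}. To choose the tuple we use a H\"older-type inequality of the kind studied by Finner \cite{Fin92}. Related Brascamp--Lieb inequalities were applied to list recovery by Brakensiek, Chen, Dhar and Zhang \cite{BCDZ25}.

\section{Preliminaries}

\subsection{Notation}

Circuits consist of unbounded fan-in AND and OR gates over literals and constants. Size is the number of gates, and depth is the largest number of gates on a path. Internal NOT gates can be removed by doubling the size. Let $\cF(n,d,S)$ be the set of $n$-variate functions with circuits of depth at most $d$ and size at most $S$. We use the standard fact \cite{Has86} that for fixed $e\ge2$, the parity of $k$ bits and its negation have depth-$e$ circuits of size $2^{O(k^{1/(e-1)})}$ with a top gate of either type.

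Logarithms are binary. We write $\Ent$ for Shannon entropy, $h_2$ for the binary entropy function, and $|v|$ for Hamming weight. We put $N=2^n$, identify $[N]$ with $\F^n$, and identify truth tables with subsets of $[N]$. A \emph{$\mu$-random} set contains each element independently with probability $\mu$. The uniform truth table is denoted by $U$.

Throughout, integers $d\ge3$ and $\alpha\ge1$ are fixed and $n$ is sufficiently large. Asymptotic notation may depend on $d$ and $\alpha$. We set
\[
m=\big\lceil (n\log n)^{1/(d-1)}\big\rceil,\qquad r=2\lceil m^{1/3}\rceil,\qquad D=n^{\alpha+1},\qquad \mu_0=2^{-\sqrt m}.
\]
Note that $m\le n^{2/3}$ and $\log D=O(\log m)$. Let $\cD$ be the class of circuits on $N$ inputs with depth at most $r$ and size at most $2^{D/2}$. It is closed under restrictions.

\subsection{Natural properties and PRFs}

We use the parametrization of \cite{LSTU26}.

\begin{definition}
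An \emph{$(n,d,S,d_\Phi,S_\Phi,\lambda)$-natural property} is a function $\Phi\in\cF(N,d_\Phi,S_\Phi)$ that vanishes on $\cF(n,d,S)$ and has $\E\Phi(U)\ge\lambda$.
\end{definition}

\begin{definition}
A random truth table $f$ \emph{$\epsilon$-fools} a class of circuits if $|\E\Phi(f)-\E\Phi(U)|<\epsilon$ for every $\Phi$ in the class. An \emph{$(n,d,S,d_\Phi,S_\Phi,\epsilon)$-PRF} is a distribution on $\cF(n,d,S)$ that $\epsilon$-fools $\cF(N,d_\Phi,S_\Phi)$.
\end{definition}

Such a PRF excludes natural properties with the same parameters and $\lambda\ge\epsilon$. We place no requirement on how the distribution is sampled, since the barrier needs none.

\subsection{The Switching Lemma for bounded sets}

\begin{definition}
A random set $\Lambda\subseteq[N]$ is \emph{$q$-bounded} if $\Pr[A\subseteq\Lambda]\le q^{|A|}$ for every $A$ with $|A|\le2D$.
\end{definition}

\begin{lemma}\label{lem:switch}
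Let $0<\mu\le1/2$. Let $y$ be $\mu$-random and let $\Lambda_1,\dots,\Lambda_r$ be $\frac{\mu}{16D}$-bounded, all mutually independent. Take a circuit in $\cD$, and fix its inputs outside $\Lambda_1\cap\dots\cap\Lambda_r$ according to $y$. With probability at least $1-2^{1-D/2}$, every gate of the restricted circuit has a decision tree of depth less than $D$.
\end{lemma}

The proof is in Appendix~\ref{app:switch}.

\section{Noise can be removed}\label{sec:noise}

The next lemma assumes nothing about the structure of $Z$.

\begin{lemma}\label{lem:noise}
Let $0<\mu\le\mu_0$. Let $Z$ be a random subset of $[N]$, and let $\xi$ be an independent $\mu$-random set. If $Z\cup\xi$ $2^{-m}$-fools $\cD$, then $Z$ $2^{-m^{1/3}}$-fools all circuits of depth at most $m^{1/3}$ and size at most $2^{n^\alpha}$.
\end{lemma}

Fix such a circuit $\Phi$, and let $\theta=2^{-2m^{1/3}}$. For each gate of $\Phi$ and each $i$, form the gate of the same type on its first $i$ children. Let $\cG$ be the set of all these gates. It contains the gates of $\Phi$, has at most $2^{3n^\alpha}$ members, and forms a circuit in $\cD$. Call $y\subseteq[N]$ \emph{unstable} if
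\[
\Pr_{\xi'}[g(y\cup\xi')\ne g(y)]>\theta\quad\text{for some }g\in\cG,
\]
where $\xi'$ is $\mu$-random. We first show that instability can be detected within $\cD$, and is therefore rare.

\begin{claim}\label{clm:unstable}
Under the hypothesis of Lemma~\ref{lem:noise}, $\Pr[Z\cup\xi\text{ is unstable}]\le2^{2-m}$.
\end{claim}

\begin{proof}
Let $k=D^2$ and $k'=\lceil\ln(2k)/\theta\rceil$. Sample independent $\mu$-random sets $\xi_{a,b}$ for $a\le k$ and $b\le k'$, and define
\[
\Psi(y)=\bigvee_{g\in\cG}\ \bigwedge_{a\le k}\ \bigvee_{b\le k'}\big[g(y\cup\xi_{a,b})\ne g(y)\big].
\]
For every outcome of the sampling, $\Psi$ has depth at most $m^{1/3}+5$ and size $O(kk'|\cG|)$, so $\Psi\in\cD$. If $y$ is unstable, then $\Psi(y)=1$ with probability at least $1-k(1-\theta)^{k'}\ge1/2$.

Now let $y$ be uniform. Both $\log(kk')$ and $r\log(32D)$ are $o(\sqrt m)$, so $kk'\mu\le(32D)^{-r}$. The set $\Lambda=\bigcup_{a,b}\xi_{a,b}$ is therefore distributed as an intersection of $r$ independent $q$-random sets with $q\le1/(32D)$. Apply Lemma~\ref{lem:switch} with bias $1/2$. Except with probability $2^{1-D/2}$, every $g\in\cG$ has a decision tree of depth less than $D$ on the subcube of strings that agree with $y$ outside $\Lambda$.

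Suppose this happens and $\Psi(y)=1$, with witness $g$. All the strings $y\cup\xi_{a,b}$ lie in the subcube. So each of the $D^2$ sets $\bigcup_b\xi_{a,b}$ contains a variable on the path of $y$ in the tree for $g$. Hence some element of $[N]$ lies in $D$ of these sets. That event has probability at most $N\binom kD(k'\mu)^D\le N2^{-D}$.

Averaging over the choice of $\Psi$, we get $\E\Psi(U)\le2^{1-D/2}+N2^{-D}\le2^{-m}$. By hypothesis $\E\Psi(Z\cup\xi)\le2^{1-m}$, and the claim follows.
\end{proof}

Call $z$ \emph{good} if $\Pr_\xi[z\cup\xi\text{ is unstable}]\le\theta$.

\begin{claim}\label{clm:correct}
If $z$ is good, then $\Pr_\xi[g(z\cup\xi)\ne g(z)]\le4\theta$ for every $g\in\cG$.
\end{claim}

\begin{proof}
Let $\xi,\xi'$ be independent $\mu$-random sets. For $g\in\cG$, goodness gives
\[
\Pr[g(z\cup\xi)\ne g(z\cup\xi\cup\xi')]\le2\theta .
\]
The same holds with $\xi$ and $\xi'$ exchanged, so $\Pr[g(z\cup\xi)\ne g(z\cup\xi')]\le4\theta$. If $\eta\le1/2$ is the probability of the less likely value of $g(z\cup\xi)$, then $\eta\le2\eta(1-\eta)\le4\theta$.

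It remains to show that the more likely value is $g(z)$. We use induction along the circuit. A literal changes value with probability at most $\mu\le4\theta$. Every $g\in\cG$ is the AND or the OR of at most two literals, constants or earlier members of $\cG$. By induction and a union bound, $\Pr[g(z\cup\xi)\ne g(z)]\le8\theta<1/2$. So $g(z)$ is the more likely value, and this probability equals $\eta\le 4\theta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
By Claim~\ref{clm:unstable} and Markov's inequality, $Z$ is good except with probability $2^{2-m}/\theta$. Apply Claim~\ref{clm:correct} to the output gate, and the hypothesis to $\Phi\in\cD$. This gives
\[
|\E\Phi(Z)-\E\Phi(U)|\le 2^{2-m}/\theta+4\theta+2^{-m}<2^{-m^{1/3}}.\qedhere
\]
\end{proof}

\section{A PRF from sparse random sets}\label{sec:framework}

We now state what we need from each of the sets in the union. Put $q=\mu_0/(32D)$.

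\begin{definition}\label{def:admissible}
Let $\Gamma\subseteq[N]$ and $2^{-20m}\le p\le2^{-5m}$. A random set $F$ is \emph{$p$-admissible for $\Gamma$} if it is an intersection $\Lambda_0\cap\Lambda_1\cap\dots\cap\Lambda_r$ of independent random subsets of $\Gamma$ such that:
\begin{enumerate}
\item[(a)] $\Pr[x\in F]=p$ for every $x\in\Gamma$;
\item[(b)] $\Pr[\{x,y\}\subseteq\Lambda_0]\le p\,2^{-3m}$ for all distinct $x,y\in\Gamma$;
\item[(c)] $\Lambda_1,\dots,\Lambda_r$ are $q$-bounded.
\end{enumerate}
\end{definition}

A $p$-random subset of $\Gamma$ is admissible. Indeed, take $\Lambda_1,\dots,\Lambda_r$ to be $q$-random and $\Lambda_0$ to be $(p/q^r)$-random. Since $q^r=2^{-O(m^{5/6})}\ge2^{-m}$, we have $(p/q^r)^2\le p\,2^{-3m}$.

\begin{lemma}\label{lem:framework}
Let $[N]$ be partitioned into at most $2^m$ classes, and suppose that each class $\Gamma$ has a $p$-admissible random set $F_\Gamma$, with the same $p$. Then there is an integer $\ell\le1/p$ such that the union $f$ of $\ell$ copies of each $F_\Gamma$, all independent, $2^{-m^{1/3}}$-fools all circuits of depth at most $m^{1/3}$ and size at most $2^{n^\alpha}$.
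\end{lemma}

The point is that, in the presence of noise, the effect of adding an admissible set is determined by $p$ and $\Gamma$ up to an error much smaller than $p$.

\begin{claim}\label{clm:step}
Let $\Phi\in\cD$ and $\mu_0/2\le\mu\le\mu_0$. Let $F$ be $p$-admissible for $\Gamma$, and let $\xi$ be an independent $\mu$-random subset of $[N]$. Then
\[
\Big|\E\Phi(\xi\cup F)-\E\Phi(\xi)-p\sum_{x\in\Gamma}\E\big[\Phi(\xi\cup\{x\})-\Phi(\xi)\big]\Big|\le3D^3p\,2^{-3m}.
\]
\end{claim}

\begin{proof}
By (a), the left side is $|\E\delta|$, where
\[
\delta=\Phi(\xi\cup F)-\Phi(\xi)-\sum_{x\in F}\big(\Phi(\xi\cup\{x\})-\Phi(\xi)\big).
\]
Let $\Lambda=\Lambda_1\cap\dots\cap\Lambda_r$. Since $q\le\mu/(16D)$, Lemma~\ref{lem:switch} applies with $y=\xi$. Except with probability $2^{1-D/2}$, the function $\Phi$ has a decision tree of depth less than $D$ on the strings that agree with $\xi$ outside $\Lambda$. We always have $|\delta|\le N+1$, so the exceptional case contributes at most $(N+1)2^{1-D/2}\le p\,2^{-3m}$.

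Fix $\xi$ and $\Lambda$ for which the tree exists. As $F\subseteq\Lambda$, the tree evaluates every term of $\delta$. Let $I$ be the set of variables on the path of $\xi$. For $x\in I$, let $I_x$ be the set of variables on the path of $\xi\cup\{x\}$. Only elements $x\in I$ contribute to the sum in $\delta$, so $|\delta|\le D$.

If $F\cap I=\emptyset$, then $\delta=0$. If $x\in I$ and $F\cap(I\cup I_x)=\{x\}$, then $\xi\cup F$ follows the path of $\xi\cup\{x\}$, and again $\delta=0$. So $\delta\ne0$ forces $\Lambda_0$ to contain a pair $\{x,y\}$ with $x\in I$ and $y\in(I\cup I_x)\setminus\{x\}$. There are at most $2D^2$ such pairs, and $\Lambda_0$ is independent of $\xi$ and $\Lambda$. By (b), this case contributes at most $2D^3p\,2^{-3m}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:framework}]
Define $\mu$ in terms of $\ell$ by $(1-\mu)(1-p)^\ell=1/2$. At $\ell=0$ we have $\mu=1/2$. While $\mu$ is positive, raising $\ell$ by one lowers $\mu$ by at most $2p<\mu_0/2$. So we can choose $\ell$ with $\mu_0/2\le\mu\le\mu_0$. Then $(1-p)^\ell>1/2$, which gives $\ell\le1/p$.

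Let $\xi$ be $\mu$-random and let $\Phi\in\cD$. In the union $f\cup\xi$, replace the copies of the sets $F_\Gamma$ one at a time by independent $p$-random subsets of $\Gamma$. By the choice of $\mu$, the final union is distributed exactly as $U$.

Consider one replacement, and condition on all the sets other than $\xi$ and the one being replaced. This restricts $\Phi$ to another circuit in $\cD$. The old set and the new one are both $p$-admissible for $\Gamma$. By Claim~\ref{clm:step}, the acceptance probability changes by at most $6D^3p\,2^{-3m}$.

There are at most $2^m/p$ replacements, so the total change is at most $6D^32^{-2m}<2^{-m}$. Thus $f\cup\xi$ $2^{-m}$-fools $\cD$, and Lemma~\ref{lem:noise} finishes the proof.
\end{proof}

\section{Construction of the sparse sets}\label{sec:sets}

\subsection{A sparse code with short lists}

The classes $\Gamma$ will be the cosets of a linear code. Large minimum distance is not enough for our purposes, since many codewords could still share a small support and be hard for a clause to separate. We need a bound on the number of codewords that are typical for any product distribution of low entropy. Put
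\[
\Delta=\frac{m}{100\log n}.
\]

\begin{lemma}\label{lem:code}
There is a matrix $H\in\F^{m\times n}$, with rows of weight at most $n/\Delta\le100m^{d-2}$, such that:
\begin{enumerate}
\item[(i)] Every nonzero vector in $\ker H$ has weight greater than $4\Delta$.
\item[(ii)] Let $A$ be contained in a coset of $\ker H$, and let $0\le\eta\le m/100$. If some product distribution $\pi^0$ on $\F^n$ has $\pi^0(x)\ge2^{-\eta}$ for all $x\in A$, then $|A|\le2^{1+\eta/\Delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Choosing the matrix.} Let $h\in\F^n$ have independent entries, each equal to $1$ with probability $1/(2\Delta)$. The rows of $H$ are independent copies of $h$. By a Chernoff bound, they all have weight at most $n/\Delta$ with probability $1-o(1)$.

For $1\le R\le n$ and $V\in\F^{R\times n}$, with column weights $k_1,\dots,k_n$, define
\[
\phi(V)=\Pr_h[Vh=0],\qquad c(V)=\sum_{i:\,k_i>0}\big(3\log n+R\,h_2(k_i/R)\big).
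\]
Expanding the indicator of $Vh=0$ in characters gives
\begin{equation}\label{eq:phi}
\phi(V)=\E_{a\in\F^R}\,(1-1/\Delta)^{|a^{\top}V|}.
\end{equation}
Since $\binom Rk\le2^{Rh_2(k/R)}$, for each $R$ we have $\sum_V2^{-c(V)}\le(1+Rn^{-3})^n\le2$.

The rows of a fixed $V$ all lie in $\ker H$ with probability $\phi(V)^m$. Take a union bound over all $R$ and all $V$ with $\phi(V)^m<2^{-c(V)}/(8n)$. With probability at least $3/4$,
\begin{equation}\label{eq:good}
m\log\frac1{\phi(V)}\le c(V)+\log(8n)\quad\text{for every $V$ with at most $n$ rows, all in }\ker H.
\end{equation}
Fix a matrix $H$ that satisfies the weight bound and \eqref{eq:good}.

\medskip\noindent\emph{Proof of (i).} Let $v$ be a single row with $u=|v|/\Delta\in(0,4]$. By \eqref{eq:phi}, $\log(1/\phi(v))\ge\log(2/(1+e^{-u}))$. The right side is concave in $u$, vanishes at $0$ and exceeds $0.9$ at $4$, so it is at least $u/5$. Thus $m\log(1/\phi(v))\ge20|v|\log n$, while $c(v)=3|v|\log n$. By \eqref{eq:good}, $v\notin\ker H$.

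\medskip\noindent\emph{Proof of (ii).} Assume that $A\ne\emptyset$. Let $\pi=\pi_1\times\dots\times\pi_n$ be a product distribution that maximizes
\[
M=\sum_{x\in A}\pi(x)^{1/\Delta}.
\]
Comparing with $\pi^0$ gives $|A|\,2^{-\eta/\Delta}\le M$, so it suffices to show that $M\le2$. Let $X$ be the random element of $A$ with $\Pr[X=x]=\pi(x)^{1/\Delta}/M$. We will show that either $X$ is nearly constant, or independent samples of $X$ give a matrix that contradicts \eqref{eq:good}.

For functions $g_i:\F\to(0,\infty)$, compare $\pi$ with the product distribution whose factors are proportional to $\pi_ig_i^\Delta$. Maximality gives
\[
\E\prod_ig_i(X_i)\le\prod_i\Big(\E_{\pi_i}g_i^\Delta\Big)^{1/\Delta}.
\]
Take $g_i(b)=e^{\varepsilon b}$ for one index $i$, and all the other functions equal to $1$. The two sides agree at $\varepsilon=0$, so their derivatives there agree too. This shows that $X_i$ has distribution $\pi_i$.

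Now let $X^1,\dots,X^j$ be independent copies of $X$. Applying the inequality to one copy at a time yields, for all $g_i:\F^j\to(0,\infty)$,
\begin{equation}\label{eq:holder}
\E\prod_ig_i(X^1_i,\dots,X^j_i)\le\prod_i\Big(\E\, g_i(X^1_i,\dots,X^j_i)^\Delta\Big)^{1/\Delta}.
\end{equation}

Let $v=X^1+X^2$, which lies in $\ker H$. Let $s_i=\Pr[v_i=1]\le1/2$, and put
\[
W(k)=\sum_i\min(1,ks_i).
\]
The entropy of a sum is at most the sum of the entropies, and entropy is at most cross-entropy. Hence
\begin{equation}\label{eq:entropy}
\sum_ih_2(s_i)\le2\sum_i\Ent(X_i)\le2\E\log\frac1{\pi^0(X)}\le2\eta\le\frac m{50}.
\end{equation}

Suppose first that $W(1)<\Delta$. Since $W(1)=\E|v|$, part (i) gives $\Pr[X^1\ne X^2]<1/4$. So some $x$ has $\Pr[X=x]>3/4$, and $M=\pi(x)^{1/\Delta}/\Pr[X=x]<2$, as required.

Suppose instead that $W(1)\ge\Delta$, and let $R$ be the largest integer with $W(R)\ge\Delta R$. Then $1\le R\le n$ and $W(R)\le W(R+1)<2\Delta R$. By concavity, $W(k)\ge\Delta k$ for $0\le k\le R$. Let $V$ be the matrix whose rows are $R$ independent copies of $v$.

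Fix $a\in\F^R$ of weight $k$, and let $Y=a^\top V$. Then
\[
\Pr[Y_i=1]=\tfrac12\big(1-(1-2s_i)^k\big)\ge\tfrac12\big(1-e^{-2ks_i}\big)\ge0.43\min(1,ks_i).
\]
Apply \eqref{eq:holder} to the $2R$ underlying copies of $X$, with $g_i=(1-1/\Delta)^{Y_i}$. Since $g_i^\Delta\le e^{-Y_i}$,
\[
\E(1-1/\Delta)^{|Y|}\le\prod_i\big(1-(1-1/e)\Pr[Y_i=1]\big)^{1/\Delta}\le e^{-W(k)/(4\Delta)}\le e^{-k/4}.
\]
Averaging over $a$ in \eqref{eq:phi} gives $\E\phi(V)\le\big((1+e^{-1/4})/2\big)^R\le2^{-R/6}$. By Jensen's inequality, $\E\log(1/\phi(V))\ge R/6$.

On the other hand, column $i$ of $V$ is nonzero with probability at most $\min(1,Rs_i)$, and $\E h_2(k_i/R)\le h_2(s_i)$ by concavity. With \eqref{eq:entropy} this gives
\[
\E c(V)\le3W(R)\log n+R\sum_ih_2(s_i)\le6R\Delta\log n+Rm/50=0.08Rm.
\]
Taking expectations in \eqref{eq:good}, we get $Rm/6\le0.08Rm+\log(8n)$. This is false for large $n$, so the second case does not occur.
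\end{proof}

From now on $H$ is fixed, and \emph{coset} means a coset of $\ker H$. There are at most $2^m$ cosets. Let $\gamma=1/(10^4d)$.

\begin{corollary}\label{cor:entropy}
If $X$ is uniform on a subset $A$ of a coset and $|A|\ge m^{1/10}$, then $\sum_i\Ent(X_i)\ge\gamma m$.
\end{corollary}

\begin{proof}
Suppose not, and let $\pi^0$ be the product of the marginals of $X$. Then $\E\log(1/\pi^0(X))<\gamma m$. By Markov's inequality, at least half of the points of $A$ have $\pi^0(x)\ge2^{-2\gamma m}$. Lemma~\ref{lem:code}(ii) gives
\[
|A|\le2^{2+2\gamma m/\Delta}=4n^{1/(50d)}<m^{1/10},
\]
a contradiction.
\end{proof}

\subsection{What a random clause sees}

A clause will read its input through a random linear map $L:\F^n\to\F^w$ with $w=O(m)$. Let $C_1=2(\alpha+2)/\gamma$ and $T=C_1m^{d-2}$. Sample $i_1,\dots,i_T\in[n]$ independently and uniformly.

\begin{itemize}
\item If $d=3$, let $w=T$ and $Lx=(x_{i_1},\dots,x_{i_T})$.
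\item If $d\ge4$, let $\kappa=d(\alpha+2)$ and $w=\kappa m$. Sample independent uniform maps $\tau_1,\dots,\tau_\kappa:[T]\to[m]$. For $a\le\kappa$ and $b\le m$, set
\[
(Lx)_{a,b}=\sum_{l:\,\tau_a(l)=b}x_{i_l}.
\]
If one of these sums has more than $2C_1m^{d-3}$ terms, replace $L$ by the zero map. By a Chernoff bound this happens with probability $o(1)$.
\end{itemize}

\begin{lemma}\label{lem:views}
Let $A$ be a subset of a coset with $|A|\le2D$. Then $\E|L(A)|\ge|A|/(4m^{1/10})$. If $|A|=2$, then $\E|L(A)|\ge15/8$.
\end{lemma}

\begin{proof}
Assume that $A\ne\emptyset$, and let $X$ be uniform on $A$. Let $A_j$ be the set of points of $A$ that agree with $X$ on $i_1,\dots,i_j$. Given these indices and $A_j$, the point $X$ is uniform on $A_j$. The conditional expectation of $\log|A_j|-\log|A_{j+1}|$ is therefore the average entropy of a coordinate of a uniform point of $A_j$. By Corollary~\ref{cor:entropy}, this is at least $\gamma m/n$ whenever $|A_j|\ge m^{1/10}$. The sets $A_j$ are nested, so summing over $j$ gives
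\[
(\alpha+2)\log n\ \ge\ \log|A|\ \ge\ T\cdot\frac{\gamma m}{n}\cdot\Pr\big[|A_T|\ge m^{1/10}\big].
\]
Since $m^{d-1}\ge n\log n$, the probability on the right is at most $1/2$.

Next we show that, with probability $1-o(1)$, every $y\in A$ with $Ly=LX$ belongs to $A_T$. For $d=3$ this always holds. For $d\ge4$, let $y\in A\setminus A_T$, and pick $l$ with $y_{i_l}\ne X_{i_l}$. Fix $\tau_a$ on all other arguments. At most one value of $\tau_a(l)$ makes all $m$ sums indexed by $a$ agree on $y$ and $X$. So all $w$ sums agree with probability at most $m^{-\kappa}\le n^{-\alpha-2}$. A union bound over the at most $2D$ points $y$, and over the event that $L$ is replaced by zero, proves the assertion.

Thus, with probability at least $1/4$, fewer than $m^{1/10}$ points of $A$ share the value $LX$. Therefore
\[
\E|L(A)|=|A|\cdot\E\frac1{|\{y\in A:Ly=LX\}|}\ge\frac{|A|}{4m^{1/10}}.
\]

If $A=\{x,y\}$, then $|x+y|>4\Delta$ by Lemma~\ref{lem:code}(i). The sampled indices all miss the support of $x+y$ with probability at most $e^{-4\Delta T/n}\le e^{-C_1/25}\le1/16$. Hence $\Pr[Lx=Ly]\le1/16+o(1)\le1/8$.
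\end{proof}

\subsection{The sets and their circuits}

A \emph{random clause} is the condition $Lx\ne z$, where $L$ is as above and $z\in\F^w$ is uniform and independent of $L$. Given a coset $\Gamma$ and an integer $t$, let $\Lambda^{(t)}$ be the set of points of $\Gamma$ that satisfy $t2^w$ independent random clauses. For $A\subseteq\Gamma$,
\begin{equation}\label{eq:survive}
\Pr[A\subseteq\Lambda^{(t)}]=\big(1-2^{-w}\E|L(A)|\big)^{t2^w}\le e^{-t\,\E|L(A)|}.
\end{equation}
Put $t=\lfloor m/r\rfloor$. Let $\Lambda_0$ be a copy of $\Lambda^{(10m)}$, and let $\Lambda_1,\dots,\Lambda_r$ be copies of $\Lambda^{(t)}$, all independent. Define
\[
F_\Gamma=\Lambda_0\cap\Lambda_1\cap\dots\cap\Lambda_r,\qquad p=(1-2^{-w})^{(10m+rt)2^w}.
\]

\begin{lemma}\label{lem:sets}
For every coset $\Gamma$, the set $F_\Gamma$ is $p$-admissible for $\Gamma$. Every outcome of $F_\Gamma$ has a circuit of depth $d-1$ and size $2^{O(m)}$.
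\end{lemma}

\begin{proof}
We have $e^{-12m}\le p\le e^{-10m}$, which is within the range of Definition~\ref{def:admissible}. Condition (a) is the equality in \eqref{eq:survive} for a single point. For (b), Lemma~\ref{lem:views} and \eqref{eq:survive} give
\[
\Pr[\{x,y\}\subseteq\Lambda_0]\le e^{-10m\cdot15/8}\le p\,2^{-3m}.
\]
For (c), they show that $\Lambda^{(t)}$ is $\exp(-t/(4m^{1/10}))$-bounded. Here $t/(4m^{1/10})=\Omega(m^{17/30})$, whereas $\log(1/q)=O(\sqrt m)$. So $\Lambda^{(t)}$ is $q$-bounded.

The set $F_\Gamma$ is the AND of $m$ parity checks and at most $11m2^w$ clauses. Each check involves at most $100m^{d-2}$ bits, so it has a circuit of depth $d-1$ and size $2^{O(m)}$ with an AND on top. For $d=3$, a clause is an OR of literals. For $d\ge4$, it is an OR of $w$ possibly negated parities of $O(m^{d-3})$ bits. Each of these has a circuit of depth $d-2$ and size $2^{O(m)}$ with an OR on top. After merging the OR gates, a clause has depth $d-2$ in both cases. Merging the top AND gates then gives depth $d-1$ and size $2^{O(m)}$.
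\end{proof}

\section{The barrier}

\begin{theorem}\label{thm:prf}
For all integers $d\ge3$ and $\alpha\ge1$ there is a constant $C$ such that, for all sufficiently large $n$ and with $m=\lceil(n\log n)^{1/(d-1)}\rceil$, there is an
\[
\big(n,\ d,\ 2^{Cm},\ m^{1/3},\ 2^{n^\alpha},\ 2^{-m^{1/3}}\big)\text{-PRF}.
\]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:framework} to the partition into cosets and the sets of Lemma~\ref{lem:sets}. The resulting function $f$ fools the required circuits. It is an OR of at most $2^m/p\le2^{21m}$ circuits of depth $d-1$ and size $2^{O(m)}$.
\end{proof}

The choice $\alpha=2$ covers every distinguisher of constant depth and size $2^{O(n)}$. This proves Theorem~\ref{thm:intro} with a constant that depends on $d$ alone. Padding extends the barrier to properties that are exponentially rare, as allowed in \cite{RR97}.

\begin{corollary}\label{cor:barrier}
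For all integers $d\ge3$ and $\alpha,a\ge1$ there is a constant $C$ such that, for all sufficiently large $n$, there is no $(n,d,S,d_\Phi,S_\Phi,\lambda)$-natural property with
\[
S\ge2^{C(n\log n)^{1/(d-1)}},\qquad d_\Phi\le n^{1/(3d-3)},\qquad S_\Phi\le2^{n^\alpha},\qquad\lambda\ge2^{-an}.
\]
\end{corollary}

\begin{proof}
Suppose that $\Phi$ is such a property. Let $n'=(a+1)n$ and $m'=\lceil(n'\log n')^{1/(d-1)}\rceil$. For functions $g$ of $n'$ variables, define
\[
\Phi'(g)=\bigvee_{u\in\ZO^{an}}\Phi\big(g(\cdot,u)\big).
\]
Restricting a circuit increases neither its size nor its depth, so $\Phi'$ vanishes on $\cF(n',d,S)$. A uniform $g$ is accepted with probability at least $1-(1-2^{-an})^{2^{an}}>1/2$. The depth of $\Phi'$ is at most $d_\Phi+1\le(m')^{1/3}$, and its size is at most $2^{(n')^{\alpha+1}}$.

We have $m'=O((n\log n)^{1/(d-1)})$. So if $C$ is large enough, the PRF of Theorem~\ref{thm:prf} for $n'$ and $\alpha+1$ is supported on $\cF(n',d,S)$. It is rejected by $\Phi'$ with probability one, a contradiction.
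\end{proof}

\section{Conclusion}

The largest depth-$d$ lower bound with an $\AC$-natural proof lies between $2^{\Omega(n^{1/(d-1)})}$ and $2^{O((n\log n)^{1/(d-1)})}$. Closing this gap would settle Question~\ref{qu:prf}.

Our construction cannot close it. By the sphere-packing bound, a code with $m\le n^{2/3}$ checks has distance $O(m/\log n)$. A clause that reads $O(m^{d-2})$ random coordinates sees a difference of that weight with constant probability only if $m^{d-1}=\Omega(n\log n)$. We therefore regard an $\AC$-natural version of the Li--Zhong lower bound as the main open problem. It would answer Question~\ref{qu:prf} in the negative and show that Theorem~\ref{thm:intro} is optimal. A second problem is to fool, at the same size, distinguishers that can count exactly, since these can express the correlation conditions used in \cite{OAI26,LZ26}.

\begin{thebibliography}{99}

\bibitem{AW85} M. Ajtai and A. Wigderson. Deterministic simulation of probabilistic constant depth circuits. In \emph{FOCS}, 1985.

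\bibitem{BCDZ25} J. Brakensiek, Y. Chen, M. Dhar and Z. Zhang. Combinatorial bounds for list recovery via discrete Brascamp--Lieb inequalities. Preprint, 2025.

\bibitem{CHHL19} E. Chattopadhyay, P. Hatami, K. Hosseini and S. Lovett. Pseudorandom generators from polarizing random walks. \emph{Theory of Computing}, 15, 2019.

\bibitem{Chu26} Chukhin. Preprint, 2026. The result is quoted as reported in \cite{LZ26}.

\bibitem{Fin92} H. Finner. A generalization of H\"older's inequality and some probability inequalities. \emph{Annals of Probability}, 20(4), 1992.

\bibitem{Gal62} R. G. Gallager. Low-density parity-check codes. \emph{IRE Transactions on Information Theory}, 8(1), 1962.

\bibitem{GNSTW16} P. Gopalan, N. Nisan, R. A. Servedio, K. Talwar and A. Wigderson. Smooth Boolean functions are easy: efficient algorithms for low-sensitivity functions. In \emph{ITCS}, 2016. arXiv:1508.02420.

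\bibitem{HLV18} E. Haramaty, C. H. Lee and E. Viola. Bounded independence plus noise fools products. \emph{SIAM Journal on Computing}, 47(2), 2018.

\bibitem{Has86} J. H{\aa}stad. Almost optimal lower bounds for small depth circuits. In \emph{STOC}, 1986.

\bibitem{Kel21} Z. Kelley. An improved derandomization of the switching lemma. In \emph{STOC}, 2021.

\bibitem{LZ26} X. Li and Y. Zhong. Short point lists for CNFs and stronger constant-depth circuit hardness. arXiv:2610.27127, 2026.

\bibitem{LSTU26} B. Loff, S. Sherif, N. Talebanfard and F. Ugazio. The Switching Lemma shows what the Switching Lemma cannot prove: an unconditional natural-proofs barrier. arXiv:2606.12631, 2026.

\bibitem{Lyu22} X. Lyu. Improved pseudorandom generators for $\mathsf{AC}^0$ circuits. In \emph{CCC}, 2022. arXiv:2301.10102.

\bibitem{OAI26} OpenAI. Beyond the square-root exponent for depth-three Boolean circuits. Preprint, \texttt{github.com/openai/math}, September 2026.

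\bibitem{Raz95} A. A. Razborov. Bounded arithmetic and lower bounds in Boolean complexity. In \emph{Feasible Mathematics II}, 1995.

\bibitem{RR97} A. A. Razborov and S. Rudich. Natural proofs. \emph{Journal of Computer and System Sciences}, 55(1), 1997.

\bibitem{TX13} L. Trevisan and T. Xue. A derandomized switching lemma and an improved derandomization of $\mathsf{AC}^0$. In \emph{CCC}, 2013.

\bibitem{Val77} L. G. Valiant. Graph-theoretic arguments in low-level complexity. In \emph{MFCS}, 1977.

\bibitem{ZP81} V. V. Zyablov and M. S. Pinsker. List concatenated decoding. \emph{Problemy Peredachi Informatsii}, 17(4), 1981.

\end{thebibliography}

\appendix

\section{Deferred proof: the Switching Lemma for bounded sets}\label{app:switch}

We use Razborov's encoding \cite{Raz95}. As in \cite{Kel21,Lyu22}, the key point is that the decoder does not need to know the set of free variables.

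\begin{claim}\label{clm:dnf}
Let $\varphi$ be a DNF or CNF of width at most $D$, and let $0<\mu\le1/2$. Let $y$ be $\mu$-random, and let $\Lambda$ be an independent $\frac{\mu}{16D}$-bounded set. After the variables outside $\Lambda$ are fixed according to $y$, the formula $\varphi$ has a decision tree of depth less than $D$, except with probability $2^{1-D}$.
\end{claim}

\begin{proof}
By negating, assume that $\varphi$ is a DNF with no contradictory terms. The canonical decision tree repeatedly takes the first term that is not yet falsified and queries all its free variables. It outputs $1$ if that term has no free variables, and $0$ if no term remains.

Fix $\Lambda$, and call $y$ \emph{bad} if this tree has depth at least $D$. For a bad $y$, choose a path of length at least $D$, and cut it at the end of the block of queries that contains its $D$-th query. We obtain terms $C_1,\dots,C_k$ and disjoint nonempty blocks $B_1,\dots,B_k\subseteq\Lambda$ of total size $j\in[D,2D]$. The block $B_i$ consists of the variables of $C_i$ that are free when $C_i$ is reached.

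Let $y'$ be $y$ with each $B_i$ reassigned so as to satisfy the literals of $C_i$ on it. For each of the $j$ variables, in the order of the queries, record:
\begin{itemize}
\item its position in its term;
\item whether it ends its block;
\item the answer given for it on the path;
\item its value in $y$.
\end{itemize}
There are at most $(8D)^j$ possible records $\sigma$ of length $j$.

The pair $(y',\sigma)$ determines the blocks and $y$, without reference to $\Lambda$. Indeed, $C_1$ is the first term satisfied by $y'$, because the earlier terms are falsified by variables outside $\Lambda$. The record then identifies $B_1$. After $B_1$ is overwritten with the answers from the path, $C_2$ is the first satisfied term, and so on. Finally, the record restores the values of $y$ on the blocks.

For an arbitrary pair $(y',\sigma)$, let $B(y',\sigma)$ be the set of variables that this procedure finds, provided it finds $j$ distinct ones. Otherwise $B(y',\sigma)$ is undefined, and the event below is false. The map $y\mapsto(y',\sigma)$ is injective on bad strings. Under the $\mu$-random distribution, the probability of $y$ is at most $\mu^{-j}$ times that of $y'$. So, for a fresh $\mu$-random $y'$,
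\[
\Pr_y[y\text{ is bad}]\le\sum_{j=D}^{2D}\ \sum_{\sigma\text{ of length }j}\mu^{-j}\Pr_{y'}[B(y',\sigma)\subseteq\Lambda].
\]
Average over $\Lambda$ and use boundedness. The result is at most
\[
\sum_{j\ge D}\Big(\frac{8D}{\mu}\Big)^j\Big(\frac{\mu}{16D}\Big)^j=2^{1-D}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
In round $i$, reveal $\Lambda_i$ and fix the variables outside $\Lambda_1\cap\dots\cap\Lambda_i$ according to $y$. We maintain that, after round $i$, every gate at height at most $i$ has a decision tree of depth less than $D$. This holds initially, for literals and constants, and further restrictions preserve it.

Condition on the first $i-1$ rounds, and suppose that they succeeded. The values of $y$ on the free variables are still $\mu$-random. The intersection of $\Lambda_i$ with the free variables is still $\frac{\mu}{16D}$-bounded and independent of those values. A gate at height $i$ is an AND or an OR of decision trees of depth less than $D$, so it is a CNF or a DNF of width at most $D$. By Claim~\ref{clm:dnf}, it fails in round $i$ with probability at most $2^{1-D}$. A union bound over the at most $2^{D/2}$ gates completes the proof.
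\end{proof}

\end{document}
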